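\documentclass[a4paper,12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{defin}[theor]{Definition}

\newcommand{\CX}{\mathcal X}
\newcommand{\CO}{\mathcal O}
\newcommand{\CL}{\mathcal L}
\newcommand{\mQ}{\mathbb Q}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\mC}{\mathbb C}
\newcommand{\FS}{\mathfrak S}
\newcommand{\FM}{\mathfrak M}
\newcommand{\ac}{\widehat{c}}
\newcommand{\ol}{\overline}
\newcommand{\adeg}{\widehat{\deg}\,}
\newcommand{\aCH}{\widehat{\mathrm{CH}}{}}
\newcommand{\aTd}{\widehat{\mathrm{Td}}}
\newcommand{\BCOV}{\mathrm{BCOV}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ord}{ord}

\title{On the BCOV invariant at finite places and its product formula}
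\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We attach a BCOV invariant to a Calabi-Yau variety of any dimension with semistable reduction over a $p$-adic field, and we show that it is a birational invariant. Over a number field, these invariants and the analytic ones satisfy an exact product formula. It extends to all dimensions the relation between the discriminant and the Faltings height of an elliptic curve.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth, projective, geometrically connected variety of dimension $n\geqslant1$ over a field. We call $X$ a Calabi-Yau variety if $\det(\Omega_X)$ is trivial. No condition is put on the groups $H^i(X,\CO_X)$.

Over $\mC$, analytic torsion attaches to such a variety a positive number $\tau_\BCOV(X)$. It was constructed by Fang, Lu and Yoshikawa \cite{FLY} for threefolds and by Eriksson, Freixas i Montplet and Mourougane \cite{EFM1} in general (see Definition \ref{deftau}). The birational invariance of $\tau_\BCOV$ was conjectured in \cite{FLY}. Maillot and R\"ossler \cite{MR} proved a weak form of it by relating $\tau_\BCOV$ to arithmetic Chern classes, and Fu and Zhang \cite{FZ}, building on \cite{Zha}, proved it in full.

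The formula of \cite{MR} and its extension in \cite{EFM2} determine $\tau_\BCOV$ only up to the absolute value of an unknown algebraic number. For an elliptic curve, the missing information is the discriminant. In this article we find the discriminant of a semistable Calabi-Yau variety of any dimension, and we prove the analogue for it of the conjecture of Fang, Lu and Yoshikawa.

Let $F$ be a number field, $S$ a non-empty open subset of $\Spec\CO_F$, and $X$ a Calabi-Yau variety over $F$. A \emph{semistable model} of $X$ is a regular, flat, projective $S$-scheme $\CX$ with generic fibre $X$, whose closed fibres are reduced divisors with strict normal crossings. Write $\Omega^r$ for the locally free sheaf of relative logarithmic $r$-forms on $\CX$, and put
$$
\omega(\CX):=H^0(\CX,\Omega^n),\qquad
\lambda(\CX):=\bigotimes_r\det R\Gamma(\CX,\Omega^r)^{(-1)^rr}.
$$
Hodge theory gives canonical metrics on these line bundles, which we recall in Section \ref{secnoether}.

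Let $v$ be a closed point of $S$, with residue field of order $q_v$. Let $Y_i$ be the components of the fibre at $v$. For a non-empty set of indices $J$, put $Y_J:=\bigcap_{j\in J}Y_j$ and $Y_J^\circ:=Y_J\setminus\bigcup_{i\notin J}Y_i$. A generator of $\omega(\CX)$ at $v$ is a section of $\Omega^n$ with divisor $\sum b_iY_i$, where $\min b_i=0$. Writing $\chi$ for the geometric $\ell$-adic Euler characteristic with compact supports, we set
\begin{equation}\label{defdelta}
\delta_v:=\sum_{i<j}\chi(Y_{ij}^\circ),\qquad
\Delta_v:=\delta_v-\sum_ib_i\,\chi(Y_i^\circ),\qquad
\tau_v(\CX):=q_v^{-\Delta_v/6}.
\end{equation}
For $\sigma:F\hookrightarrow\mC$, let $X_\sigma$ be the resulting complex variety. For a rational section $s$ of a line bundle on $S$, put $\|s\|_v:=q_v^{-\ord_v(s)}$.

\begin{theor}\label{mainth}
Let $\CX$ be a semistable model of $X$ over $S$.

{\rm(A)} For some $N\geqslant1$, the bundle $(\omega(\CX)^{\chi(X)}\otimes\lambda(\CX)^{-12})^N$ has a rational section $s$ such that
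$$
\|s\|_v=\tau_v(\CX)^{6N}\quad\text{and}\quad\|s\|_\sigma=\tau_\BCOV(X_\sigma)^{6N}
$$
for every closed point $v$ of $S$ and every $\sigma$. In particular, if $S=\Spec\CO_F$ then
\begin{equation}\label{product}
\sum_\sigma\log\tau_\BCOV(X_\sigma)+\sum_v\log\tau_v(\CX)
=2\,\adeg\ol\lambda(\CX)-\frac{\chi(X)}6\,\adeg\ol\omega(\CX).
\end{equation}

{\rm(B)} Let $\CX'$ be a semistable model over $S$ of a Calabi-Yau variety $X'$, and suppose that $X_{\ol F}$ and $X'_{\ol F}$ are birational. Then $\tau_v(\CX)=\tau_v(\CX')$ for every $v$. Moreover,
$$
\ac_1(\ol\omega(\CX))=\ac_1(\ol\omega(\CX'))\quad\text{and}\quad
\ac_1(\ol\lambda(\CX))=\ac_1(\ol\lambda(\CX'))\quad\text{in }\aCH^1(S)_\mQ.
$$

{\rm(C)} Suppose that $S=\Spec\CO_F$. Let $h(H^k(X))$ be the Kato-Koshikawa height of the $k$-th cohomology of $X$ modulo torsion, as defined in Section \ref{secC}. Then
$$
\adeg\ol\lambda(\CX)=\sum_k(-1)^kh(H^k(X))+\sum_v\varepsilon_v\log q_v,
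$$
where $\varepsilon_v$ is the integer \eqref{defeps}. It vanishes if the logarithmic de Rham cohomology of $\CX$ has no torsion at $v$. It also vanishes if $H^\bullet(X_\sigma,\mZ)$ has no $p$-torsion and $(2n-1)e_v<p-1$, where $p$ is the residue characteristic and $e_v$ the absolute ramification index.
\end{theor}

By (B), the number $\tau_v(\CX)$ does not depend on the model. We call it the BCOV invariant of $X$ at $v$.

If $n=1$, then $\Delta_v$ is the valuation of the minimal discriminant and $-\adeg\ol\lambda$ is $[F:\mQ]$ times the Faltings height in Deligne's normalisation. Kronecker's limit formula gives $\tau_\BCOV(\mC/(\mZ+z\mZ))=4\pi\,\mathrm{Im}(z)|\eta(z)|^4$, with $\eta(z)$ the Dedekind function. Thus \eqref{product} is in this case the formula of Faltings \cite{Fal}.

If $X$ is a threefold with $H^1(X,\CO_X)=H^2(X,\CO_X)=0$, the restriction of (A) to the generic point of $S$ is the main formula of \cite[Sec.~2]{MR}.\footnote{The coefficient of $\ac_1(H^0(X,\ol\Omega{}^3))$ comes out as $-3-\chi(X)/12$, where \cite{MR} has $-\chi(X)/12$. The difference is harmless there, because that class is shown separately to be a birational invariant.}

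The closest earlier results concern complex base curves. The asymptotics of $\tau_\BCOV$ along a degeneration are studied in \cite{Yos,EFM1}, and the birational invariance of the leading term is proved for threefolds in \cite{Yos}. Mordant \cite{Mor} computes the alternating sum of the Griffiths heights of a family over a complex curve, and the term $\delta_v$ is the analogue of his local term. Eriksson and Freixas i Montplet \cite{EF} construct a canonical isomorphism of $\mQ$-line bundles $\lambda^{12}\simeq\omega^\chi$ for smooth families. As to (C), Koshikawa \cite[Prop.~4.10]{Kos1} bounds the difference between the two kinds of heights when Hodge cohomology is torsion-free, and the de Rham lattices are compared in \cite{BMS,CK} under hypotheses of torsion-freeness.

The proofs run as follows. In Section \ref{secnoether} we derive from the arithmetic Riemann-Roch theorem a Noether formula for semistable arithmetic varieties, which for curves is that of Faltings and Moret-Bailly \cite{Fal,MB}. The choice of bundles is the one made in \cite{MR}. Part (A) follows from this formula. For (B) we use $p$-adic volumes, as in Batyrev's theorem \cite{Bat}. The main observation is that $\Delta_v$ is the rate at which the total Frobenius weight of the volume grows under ramified extensions. Neither resolution of singularities nor weak factorisation is needed in mixed characteristic. Part (C) is an index computation in Breuil-Kisin cohomology.

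{\bf Remark.} Three limitations should be noted. The existence of a semistable model is a hypothesis: it holds if $S$ is small enough, but semistable reduction at every prime is not known in general. We do not claim that $\varepsilon_v$ always vanishes. Finally, the last equality in (B) uses the theorem of Fu and Zhang, which we do not reprove.

\section{The invariant $\tau_\BCOV$ and a Noether formula for semistable varieties}\label{secnoether}

Until Definition \ref{deftau}, the canonical bundle of $X$ need not be trivial. Let $f:\CX\to S$ be a semistable model and let $T$ be the dual of $\Omega^1$. If $\pi$ is a uniformiser at $v$, then near a point of $Y_J^\circ$ the scheme $\CX$ is \'etale over
\begin{equation}\label{chart}
\CO_{S,v}[t_0,\dots,t_n]/(t_0\cdots t_m-\pi),\qquad m=|J|-1,
\end{equation}
and $t_0,\dots,t_m$ are equations of the $Y_j$ with $j\in J$. There $\Omega^1$ is generated by $d\log t_0,\dots,d\log t_m$ and $dt_{m+1},\dots,dt_n$, subject to $\sum_{j\leqslant m}d\log t_j=0$.

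We follow the conventions of \cite{GS}. Thus $\ac_1(\ol L)=(\mathrm{div}\,s,-\log\|s\|^2)$ and $a(x)=(0,x)$. We write $[v]$ for $(v,0)$.

The generic fibre of $\lambda(\CX)$ is $\bigotimes_kL_k^{(-1)^k}$, where
$$
L_k:=\bigotimes_{r+s=k}\det H^s(X,\Omega_X^r)^{r}=\bigotimes_{r\geqslant1}\det\Fil^rH^k_\dR(X).
$$
Let $\gamma_k$ be the exterior product of a basis of the lattice $(2\pi)^{k/2}H^k(X_\sigma,\mZ)/\text{torsion}$. If $\xi\in L_k\otimes_\sigma\mC$, the Hodge decomposition allows us to write $\xi\otimes\ol\xi=z\cdot\gamma_k^{\otimes k}$ with $z\in\mC$, and we put $\|\xi\|^2:=|z|$. Apart from the power of $2\pi$, this is Kato's metric \cite{Kat}. It defines $\ol\lambda(\CX)$. In the Calabi-Yau case, $\ol\omega(\CX)$ is defined by $\|\eta\|^2:=(2\pi)^{-n}|\int_{X_\sigma}\eta\wedge\ol\eta|$.

Choose a conjugation-invariant K\"ahler metric $g$ on $\coprod_\sigma X_\sigma$. The $L^2$-metrics are taken with respect to $\nu^n/n!$, where $\nu=\frac{i}{2\pi}\sum g_{\alpha\ol\beta}\,dz_\alpha\wedge d\ol z_\beta$. Let $\det'\square^{r,s}$ be the regularised determinant of the $\ol\partial$-Laplacian on $(r,s)$-forms, and put
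$$
\vartheta(X_\sigma,g):=\sum_{r,s}(-1)^{r+s}rs\log{\det}'\square^{r,s}+\sum_k(-1)^kk\log\|\gamma_k\|_{L^2}.
$$

\begin{lemma}\label{lemmetric}
Let $\lambda_Q$ be $\lambda(\CX)$ with its Quillen metric. Then $\ac_1(\lambda_Q)=\ac_1(\ol\lambda(\CX))-a(\vartheta)$.
\end{lemma}
\begin{proof}
The Hodge decomposition is orthogonal and complex conjugation preserves the $L^2$-norm. Hence, for $\xi\in L_k\otimes_\sigma\mC$,
$$
\|\xi\|^2_{L^2}=\|\xi\otimes\ol\xi\|_{L^2}=\|\xi\|^2\,\|\gamma_k\|^k_{L^2}.
$$
On $\det R\Gamma(\Omega^r)$, the squared Quillen norm is the squared $L^2$-norm multiplied by $\prod_s(\det'\square^{r,s})^{(-1)^ss}$. The lemma follows on taking alternating products.
\end{proof}

The contribution of the singular fibres rests on the next two lemmas.

\begin{lemma}\label{lemGB}
Let $d=\dim Y_J$. The degree of $c_d(T|_{Y_J})$ over the residue field is $\chi(Y_J^\circ)$.
\end{lemma}
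\begin{proof}
Put $D:=Y_J\setminus Y_J^\circ$. The charts \eqref{chart} show that the residues along the $Y_j$, $j\in J$, give an exact sequence
$$
0\to\Omega^1_{Y_J}(\log D)\to\Omega^1|_{Y_J}\to\CO^J/\CO\to0.
$$
So $c_d(T|_{Y_J})=c_d(T_{Y_J}(-\log D))$. The degree of this class is $\chi(Y_J^\circ)$ by the logarithmic Gauss-Bonnet formula. That formula holds in any characteristic, since the residue sequence reduces it, by induction on the number of components of $D$, to the case $D=\emptyset$.
\end{proof}

Let $y_i:=(Y_i,0)\in\aCH^1(\CX)$. In what follows, $Y_i$ runs over the components of the singular fibres.

\begin{lemma}\label{lemTodd}
The arithmetic Todd class of $f$ satisfies
$$
\aTd(f)=\aTd(\ol T)\Big(1+\frac1{12}\sum_{i<j}y_iy_j+\text{terms of degree $>2$}\Big).
$$
\end{lemma}
\begin{proof}
Let $\Omega_{\CX/S}$ be the sheaf of ordinary K\"ahler differentials, and let $Y$ be the sum of the singular fibres. The rule $d\log t\mapsto(\ord_{Y_i}t)_i$ gives an exact sequence
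$$
0\to\Omega_{\CX/S}\to\Omega^1\to\Big(\bigoplus_i\CO_{Y_i}\Big)\Big/\CO_Y\to0.
$$
Indeed, in a chart \eqref{chart} the first map is induced by $dt_j\mapsto t_j\,d\log t_j$ for $j\leqslant m$. It sends the relation $d(t_0\cdots t_m)$ to $\pi$ times the relation $\sum d\log t_j$. Exactness then follows from the snake lemma, because $Y$ is reduced and so $\CO_Y\to\bigoplus\CO_{Y_i}$ is injective.

Since $\CX$ is regular, hermitian coherent sheaves have classes in $\widehat K_0(\CX)$, and $\aTd(f)$ is the Todd class of the dual of $[\ol\Omega_{\CX/S}]$ (see \cite[Sec.~2]{GS}). Our sequence is an isometry on the generic fibre, so no Bott-Chern class occurs, and
$$
[\ol\Omega_{\CX/S}]=[\ol\Omega{}^1]+\sum_i\big([\ol\CO(-Y_i)]-1\big)-\big([\ol\CO(-Y)]-1\big),
$$
where the line bundles have trivial metrics. With $\mathrm{td}(y):=y/(1-e^{-y})$, this gives
$$
\aTd(f)=\aTd(\ol T)\cdot\prod_i\mathrm{td}(y_i)\cdot\mathrm{td}\Big(\sum_iy_i\Big)^{-1}.
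$$
It remains to use $\log\mathrm{td}(y)=y/2-y^2/24+\cdots$.
\end{proof}

Consider now the virtual hermitian bundle $\ol V:=\sum_r(-1)^rr\,\ol\Omega{}^r$. The arithmetic Riemann-Roch theorem \cite[Th.~7]{GS} applies to projective morphisms of regular arithmetic varieties that are smooth on the generic fibre. It gives
\begin{equation}\label{ARR}
\ac_1(\lambda_Q)=f_*\big(\aTd(f)\,\widehat{\mathrm{ch}}(\ol V)\big)^{(1)}-a\Big(\int_{X_\sigma}R(T)\,\mathrm{Td}(T)\,\mathrm{ch}(V)\Big)
\end{equation}
in $\aCH^1(S)_\mQ$. Here $R(T)$ begins with $\rho\,c_1(T)$, where $\rho:=2\zeta'(-1)+\zeta(-1)$.

Let $x_1,\dots,x_n$ be formal Chern roots of $T$. Differentiating $\prod_j(1-ye^{-x_j})$ with respect to $y$ at $y=1$, we get the classical identity
$$
\mathrm{Td}(T)\,\mathrm{ch}(V)=-x_1\cdots x_n\sum_j\frac1{e^{x_j}-1}
=-c_{n-1}+\frac n2\,c_n-\frac1{12}\,c_1c_n+\cdots,
$$
where the omitted terms have degree $>n+1$. This is an identity of symmetric power series, so it holds for arithmetic classes too. The integral in \eqref{ARR} is therefore $-\rho\int c_1c_{n-1}$. By Lemma \ref{lemTodd}, the part of degree $n+1$ of $\aTd(f)\widehat{\mathrm{ch}}(\ol V)$ is
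$$
-\frac1{12}\Big(\ac_1(\ol T)\,\ac_n(\ol T)+\sum_{i<j}y_iy_j\,\ac_{n-1}(\ol T)\Big).
$$
We have $y_iy_j=(Y_{ij},0)$. So Lemma \ref{lemGB} shows that the direct image of the sum over $i<j$ is $\sum_v\delta_v[v]$. With Lemma \ref{lemmetric}, we arrive at the Noether formula
\begin{equation}\label{noether}
\boxed{\,12\,\ac_1(\ol\lambda(\CX))=-f_*\big(\ac_1(\ol T)\,\ac_n(\ol T)\big)-\sum_v\delta_v[v]+12\,a\Big(\vartheta+\rho\int c_1c_{n-1}\Big)\,}
\end{equation}
in $\aCH^1(S)_\mQ$.

In the Calabi-Yau case, the archimedean terms of \eqref{noether} will combine into the following quantity.

\begin{defin}\label{deftau}
Let $X_\sigma$ be Calabi-Yau, let $\eta$ be a non-zero holomorphic $n$-form on it, and let $|\eta|_g$ be its pointwise norm. Then
$$
\log\tau_\BCOV(X_\sigma):=\vartheta(X_\sigma,g)-\frac1{12}\int_{X_\sigma}\log\Big(\frac{|\eta|_g^2}{\|\eta\|^2}\Big)\,c_n(T,g).
$$
\end{defin}

This is the invariant of \cite[Sec.~5]{EFM1}, where it is shown to be independent of $g$. Our normalisation differs from those of \cite{EFM1} and \cite{FZ} by factors that depend only on $n$ and on the Hodge numbers.

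\section{Proof of Theorem \ref{mainth}}

\subsection{Proof of (A)}

The natural map $f^*\omega(\CX)\to\Omega^n$ is an isomorphism on the generic fibre. Its divisor is $\sum_ib_iY_i$, summed over all the fibres. Hence
$$
-\ac_1(\ol T)=\ac_1(\ol\Omega{}^n)=f^*\ac_1(\ol\omega(\CX))+\sum_ib_iy_i-a\Big(\log\frac{|\eta|^2_g}{\|\eta\|^2}\Big).
$$
Multiply by $\ac_n(\ol T)$ and apply $f_*$. The projection formula and Lemma \ref{lemGB} give
$$
-f_*\big(\ac_1(\ol T)\ac_n(\ol T)\big)=\chi(X)\,\ac_1(\ol\omega(\CX))+\sum_v\Big(\sum_ib_i\chi(Y_i^\circ)\Big)[v]-a\Big(\int\log\frac{|\eta|_g^2}{\|\eta\|^2}\,c_n(T,g)\Big).
$$
Substituting this in \eqref{noether}, we obtain
\begin{equation}\label{eqA}
\chi(X)\,\ac_1(\ol\omega(\CX))-12\,\ac_1(\ol\lambda(\CX))=\Big(\sum_v\Delta_v\,v,\ \big(-12\log\tau_\BCOV(X_\sigma)\big)_\sigma\Big)
\end{equation}
in $\aCH^1(S)_\mQ$. After multiplication by a suitable $N\geqslant1$, this holds in $\aCH^1(S)$. So there is a rational section $s$ with $\ord_v(s)=N\Delta_v$ and $\|s\|_\sigma^2=\tau_\BCOV(X_\sigma)^{12N}$. Computing the arithmetic degree with this section gives \eqref{product}. \qed

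\subsection{Proof of (B)}

We first work locally. Let $K$ be a finite extension of $\mQ_p$, with residue field $\mathbb F_q$ and uniformiser $\pi$. Let $X$ be a Calabi-Yau variety over $K$ with a semistable model $\CX$ over $\CO_K$. Here it is enough that $\CX$ be proper. Let $\Delta(\CX)$ be the integer $\Delta_v$ of \eqref{defdelta}, and let $\eta$ generate $\omega(\CX)$.

For a finite extension $K'/K$ with residue field of order $q'$, put
$$
I(K'):=q'^{\,n}\int_{X(K')}|\eta|.
$$
The integral is normalised so that $\CO_{K'}$ has measure $1$ and a uniformiser of $K'$ has absolute value $1/q'$. The next lemma is the $p$-adic form of a standard formula for motivic zeta functions (compare \cite{SV,HN}).

\begin{lemma}\label{lemvol}
If $K'/K$ has ramification index $e$ and residue degree $d$, then
$$
I(K')=I_e(d):=\sum_{J\neq\emptyset}\#Y_J^\circ(\mathbb F_{q^d})\,(q^d-1)^{|J|-1}\sum_{\substack{a\in\mZ_{>0}^J\\ \sum a_j=e}}q^{-d\sum a_jb_j}.
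$$
For all $e$ and $d_0$, the limit superior of $I_e(d)^{1/d}$ over the multiples $d$ of $d_0$ is $q^n$.
\end{lemma}
\begin{proof}
Put $q'=q^d$. By properness, $X(K')=\CX(\CO_{K'})$. Let $x\in Y_J^\circ(\mathbb F_{q'})$ and choose a chart \eqref{chart} at $x$. Up to a unit,
$$
\eta=t_0^{b_0}\cdots t_m^{b_m}\;d\log t_1\wedge\dots\wedge d\log t_m\wedge dt_{m+1}\wedge\dots\wedge dt_n.
$$
By Hensel's lemma, the points reducing to $x$ correspond to the tuples in which $t_0,\dots,t_m$ have positive valuations and product $\pi$, while $t_{m+1},\dots,t_n$ lie in given residue classes. The valuations $a_0,\dots,a_m$ of $t_0,\dots,t_m$ have sum $e$, and $t_0$ is determined by $t_1,\dots,t_m$. So the points with given $(a_j)$ have measure
$$
q'^{\,-\sum a_jb_j}\,(1-1/q')^m\,q'^{\,-(n-m)}.
$$
Summing over $(a_j)$ and $x$ gives the formula.

Every term of $I_e(d)$ is non-negative and $O(q^{dn})$. By the Lang-Weil estimates, a term with $J=\{i\}$ and $b_i=0$ is at least $q^{dn}/2$ when $d$ is large and sufficiently divisible.
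\end{proof}

Consider the ring of sequences $u(d)=\sum_\alpha m_\alpha\alpha^d$, $d\geqslant1$, where the sum is finite, $\alpha\in\mC^*$ and $m_\alpha\in\mZ$. The sequence determines the $m_\alpha$, so we may put
$$
\chi(u):=\sum m_\alpha,\qquad w(u):=\sum m_\alpha\log_q|\alpha|.
$$
Then $\chi$ is a ring homomorphism, $w$ is additive, and
\begin{equation}\label{leibniz}
w(uu')=w(u)\chi(u')+\chi(u)w(u').
\end{equation}
The number $w(u)$ is unchanged if we replace $u$ by $d\mapsto u(d_0d)$ and $q$ by $q^{d_0}$. By Grothendieck's trace formula, the sequence $\#Y_J^\circ(\mathbb F_{q^d})$ lies in this ring, and its image under $\chi$ is $\chi(Y_J^\circ)$.

\begin{prop}\label{propweight}
For every $e\geqslant1$, we have $w(I_e)=w(I_1)+(e-1)\,\Delta(\CX)$.
\end{prop}
\begin{proof}
We have $\chi(q^d-1)=0$ and $w(q^d-1)=1$. Apply \eqref{leibniz} to each term of $I_e$. The terms with $|J|\geqslant3$ contribute nothing. If $J=\{i,j\}$, the inner sum has $e-1$ terms, so the contribution is $(e-1)\chi(Y_{ij}^\circ)$. If $J=\{i\}$, it is $w(\#Y_i^\circ)-e\,b_i\,\chi(Y_i^\circ)$. Therefore
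$$
w(I_e)=\sum_iw(\#Y_i^\circ)-e\sum_ib_i\,\chi(Y_i^\circ)+(e-1)\sum_{i<j}\chi(Y_{ij}^\circ).\qedhere
$$
\end{proof}

\begin{prop}\label{proplocal}
For $i=1,2$, let $K_i\subset\ol\mQ_p$ be finite over $\mQ_p$. Let $X_i$ be a Calabi-Yau variety over $K_i$ with a proper semistable model $\CX_i$, and let $\eta_i$ generate $\omega(\CX_i)$. Suppose that $\phi:X_1\dashrightarrow X_2$ is a birational map over $\ol\mQ_p$. Then $\phi^*\eta_2$ is the product of $\eta_1$ by a $p$-adic unit, and
$$
\frac{\Delta(\CX_1)}{e(K_1/\mQ_p)}=\frac{\Delta(\CX_2)}{e(K_2/\mQ_p)}.
$$
\end{prop}
\begin{proof}
Let $M$ be a finite extension of $K_1K_2$ over which $\phi$ is defined, and put $e_i:=e(M/K_i)$. The form $\phi^*\eta_2$ is regular and non-zero, so $\phi^*\eta_2=c\,\eta_1$ with $c\in M^*$. The map $\phi$ is an isomorphism between dense open subsets, whose complements have measure zero. Hence the integrals attached to $X_1$ and $X_2$ satisfy
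$$
I^{(2)}(M')=|c|_{M'}\,I^{(1)}(M')
$$
for every finite extension $M'/M$. Let $M'$ run through the unramified extensions of $M$. The last statement of Lemma \ref{lemvol} gives $|c|=1$, so $I^{(1)}(M')=I^{(2)}(M')$ for all $M'$.

Using the unramified extensions of $M$ again, we get $w(I^{(1)}_{e_1})=w(I^{(2)}_{e_2})$. Using those of a ramified quadratic extension of $M$, we get $w(I^{(1)}_{2e_1})=w(I^{(2)}_{2e_2})$. By Proposition \ref{propweight}, the difference of these two equations is $e_1\Delta(\CX_1)=e_2\Delta(\CX_2)$. Dividing by $e(M/\mQ_p)$ gives the result.
\end{proof}

Now return to the situation of (B). Proposition \ref{proplocal}, with $K_1=K_2=F_v$, gives $\tau_v(\CX)=\tau_v(\CX')$.

Let $F'/F$ be a finite extension over which a birational map $\phi:X\dashrightarrow X'$ is defined, and let $S'$ be the normalisation of $S$ in $F'$. By the same proposition, $\phi^*$ identifies the pull-backs of $\omega(\CX')$ and $\omega(\CX)$ to $S'$. It is an isometry, by the change of variables formula. Taking norms from $S'$ to $S$, we obtain $\ac_1(\ol\omega(\CX))=\ac_1(\ol\omega(\CX'))$ in $\aCH^1(S)_\mQ$.

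Finally, $X_\sigma$ and $X'_\sigma$ are birational for every $\sigma$. Birational complex projective Calabi-Yau varieties have the same Hodge numbers, by Kontsevich's theorem, and the same BCOV invariant, by the main theorem of \cite{FZ}. Thus every term of \eqref{eqA} other than $\ac_1(\ol\lambda)$ is the same for $\CX$ and $\CX'$. This proves (B). \qed

\medskip
{\bf Example.} By Proposition \ref{proplocal}, if $\Delta(\CX)\neq0$ then no Calabi-Yau variety birational to $X_{\ol K}$ has potentially good reduction. Suppose that $p\neq2$ and $n\geqslant2$, and that $X$ has a regular model whose special fibre is smooth apart from $\mu$ ordinary double points. Adjoining $\sqrt\pi$ and blowing up these points gives a semistable model. Each exceptional component is geometrically a smooth quadric of dimension $n$ with $b_i=n-1$, and it meets the main component in a smooth quadric of dimension $n-1$. Hence $\Delta=\mu(n+1)$ for $n$ odd and $\Delta=\mu(2-n)$ for $n$ even. This matches the behaviour of $\tau_\BCOV$ along complex nodal degenerations found in \cite{EFM1}.

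\subsection{Proof of (C)}\label{secC}

Fix $v$ and put $K=F_v$. Let $W$ be the ring of Witt vectors of the residue field, and let $\FS:=W[[u]]$, with Frobenius $\varphi(u)=u^p$. Let $E\in\FS$ be the Eisenstein polynomial of $\pi$, so that $\FS/E=\CO_K$. The ring $\FS$ is regular local of dimension $2$, and $\varphi$ is finite and flat.

We first define the height. Kisin \cite{Kis} attaches to the semistable Galois lattice $H^k(X_{\ol K},\mZ_p)/\text{torsion}$ a free $\FS$-module $\FM^k$ with an injection $\varphi^*\FM^k\subset\FM^k$, whose cokernel is killed by a power of $E$. The quotient $\varphi^*\FM^k/E$ is a lattice in $H^k_\dR(X_K)$. Put
$$
\FM^{k,r}:=\varphi^*\FM^k\cap E^r\FM^k,\qquad
D^{k,r}:=\FM^{k,r}/E\FM^{k,r-1}\subset\varphi^*\FM^k/E.
$$
Then $D^{k,r}$ is a lattice in $\Fil^rH^k_\dR(X_K)$, and $\CL_{k,v}:=\bigotimes_{r\geqslant1}\det D^{k,r}$ is a lattice in $L_k\otimes K$. For almost all $v$ it agrees with the lattice given by $\CX$ (see the end of the proof of Lemma \ref{lemrat}). With the metric of Section \ref{secnoether}, these lattices define a hermitian line bundle $\ol\CL_k$, and we put $h(H^k(X)):=\adeg\ol\CL_k$.

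This is Kato's height \cite{Kat}, not divided by $[F:\mQ]$, with the integral structure taken from Breuil-Kisin modules as in \cite{Kos1}. Koshikawa forms the filtration after passing to a divided power envelope of $\FS$, which gives the same lattices $D^{k,r}$ when $p\geqslant k$.

We need the following facts on logarithmic prismatic cohomology. Here $U$ runs over the affine open subsets of the completion of $\CX$ along the fibre at $v$.

\begin{theor}[\v{C}esnavi\v{c}ius, Koshikawa, Yao]\label{thprism}
There are complexes of $\FS$-modules $C(U)$ in degrees $\geqslant0$, with a Frobenius map $\varphi:\varphi^*C(U)\to C(U)$, which are functorial in $U$, satisfy Zariski descent, and have the following properties.
\begin{itemize}
\item[\rm(a)] $H^i(C(U)\otimes^L E^i\FS/E^{i+1}\FS)\simeq\Omega^i(U)$, and the Bockstein map is the de Rham differential.
\item[\rm(b)] $\varphi$ identifies $\varphi^*C(U)$ with the d\'ecalage $L\eta_EC(U)$.
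\item[\rm(c)] The complex $C$ of global sections is perfect, and $H^k(C)[1/p]$ is free over $\FS[1/p]$. The double dual of $H^k(C)$ is $\FM^k$, and the embedding of $\varphi^*\FM^k/E$ in de Rham cohomology is the one induced by {\rm(a)} and {\rm(b)}.
\item[\rm(d)] If $(k-1)e_v<p-1$, then $H^k(C)\simeq H^k(X_{\ol K},\mZ_p)\otimes_{\mZ_p}\FS$.
\end{itemize}
\end{theor}
\begin{proof}
See \cite{Kos2} and \cite[Th.~2 and Th.~10]{KY}. The freeness in (c) is \cite[Prop.~4.3]{BMS}. The identification of the double dual uses the \'etale comparison and the fact that a module of finite $E$-height is determined by its \'etale realisation \cite{Kis}. The compatibility with de Rham cohomology can be checked after the flat base change $\FS\to A_{\mathrm{inf}}$, where it is contained in \cite[Sec.~6 and 8]{CK}.
\end{proof}

Let $Z^k$ and $Q^k$ be the kernel and cokernel of $H^k(C)\to\FM^k$. The first is killed by a power of $p$, and the second has finite length. For a map $\psi$ whose kernel and cokernel have finite length, put $\ind\psi:=\ell(\coker\psi)-\ell(\ker\psi)$. This index is additive under composition. Since $\varphi$ becomes an isomorphism when $E$ is inverted, we may define
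\begin{equation}\label{defeps}
\varepsilon_v:=\sum_k(-1)^k\Big(\ind(\varphi^*Z^k\to Z^k)-\ind(\varphi^*Q^k\to Q^k)\Big).
\end{equation}

The next lemma recalls the Nygaard filtration in the form that we need.

\begin{lemma}\label{lemnyg}
There are complexes $N^n\to\dots\to N^0=\varphi^*C$ with compatible maps $N^r\to E^rC$, such that $N^n\to E^nC$ is a quasi-isomorphism. For $1\leqslant r\leqslant n$ there is a distinguished triangle
\begin{equation}\label{triangle}
N^{r-1}\xrightarrow{\ E\ }N^r\to R\Gamma(\CX_{\CO_K},\Omega^{\geqslant r}),
\end{equation}
which maps to the de Rham comparison triangle $N^0\xrightarrow{E}N^0\to R\Gamma(\CX_{\CO_K},\Omega^\bullet)$. The composite $N^0\to N^n\simeq E^nC\simeq C$ of the maps $E$ is $\varphi$.
\end{lemma}
\begin{proof}
Represent $U\mapsto C(U)$ by a presheaf $G$ of $E$-torsion-free complexes. By (a), $H^0$ has no $E$-torsion, so we may truncate and assume that $G$ lies in degrees $\geqslant0$. Define subcomplexes $G_r$ by
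$$
G_r^i:=\{x\in E^{\max(i,r)}G^i\ :\ dx\in E^{\max(i+1,r)}G^{i+1}\}.
$$
Thus $G_{-1}=G_0=\eta_EG$. Let $N^r$ be the \v{C}ech complex of $G_r$ for a finite affine cover. Then $N^0\simeq\varphi^*C$ by (b).

We have $G_r/G_{r+1}=\tau_{\leqslant r}(E^rG/E^{r+1}G)$. By (a), the truncation has no effect on cohomology when $r\geqslant n$. So $E^nG/G_n$ is quasi-isomorphic to $E^rG/G_r$ for every $r\geqslant n$. The latter lies in degrees $\geqslant r$, and hence $E^nG/G_n$ is acyclic.

For $i\geqslant r\geqslant0$, send $x\in G_r^i$ to its class in $H^i(E^iG/E^{i+1}G)=\Omega^i$. This is a surjection of complexes $G_r\to\Omega^{\geqslant r}$, whose kernel $G'_r$ contains $EG_{r-1}$. We claim that $G'_r/EG_{r-1}$ is acyclic. It vanishes in degrees $\leqslant r-2$. An element of $G'_r$ of degree $i\geqslant r-1$ is, modulo a boundary in $G'_r$, of the form $E^{i+1}x$ with $x\in G^i$. If its differential lies in $EG_{r-1}$, then $dx\in EG^{i+1}$, and so $E^{i+1}x\in EG_{r-1}$. This proves the claim and gives the triangles. The remaining assertions are clear from the construction.
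\end{proof}

By \eqref{triangle}, the modules $H^{k,r}:=H^k(N^r)$ are finitely generated. The maps from $N^r$ to $\varphi^*C$ and $E^rC$ induce a map $H^{k,r}\to\FM^{k,r}$. Call its kernel $Z^{k,r}$ and its cokernel $Q^{k,r}$.

\begin{lemma}\label{lemrat}
For $0\leqslant r\leqslant n$, the module $Z^{k,r}$ is killed by a power of $p$, and $Q^{k,r}$ has finite length.
\end{lemma}
\begin{proof}
Put $P^r:=H^{k,r}[1/p]$ and $P:=H^k(C)[1/p]$. Then $P^0=\varphi^*P$ is free and embeds in $P$.

We show by induction on $r$, for all $k$ at once, that $P^r\to P^0$ is injective. If this holds for $r-1$, then $E:P^{r-1}\to P^r$ is injective for every $k$. So \eqref{triangle} gives an exact sequence
$$
0\to P^{r-1}\xrightarrow{E}P^r\to H^k(X_K,\Omega^{\geqslant r})\to0.
$$
It maps to the exact sequence $0\to P^0\to P^0\to H^k_\dR(X_K)\to0$. The map on the right is injective, because the Hodge-de Rham spectral sequence degenerates over $K$. Hence $P^r\subset P^0$, and moreover $P^r\cap EP^0=EP^{r-1}$.

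Clearly $P^r\subset P^0\cap E^rP$. Conversely, let $x\in P^0\cap E^rP$. Then $E^{n-r}x\in E^nP=P^n$. Applying $P^s\cap EP^0=EP^{s-1}$ for $s=n,\dots,r+1$, we find that $x\in P^r$. Thus $H^{k,r}\to\FM^{k,r}$ is bijective once $p$ is inverted.

Once $E$ is inverted, this map becomes $H^k(C)[1/E]\to\FM^k[1/E]$, which is surjective. So $Q^{k,r}$ is supported at the closed point.

If the Hodge cohomology of $\CX$ has no torsion at $v$, then the spectral sequence degenerates over $\CO_K$ and the $H^k(C)$ are free (see the last paragraph of this section). The argument above then works without inverting $p$, and it gives $D^{k,r}=H^k(\CX_{\CO_K},\Omega^{\geqslant r})$.
\end{proof}

We can now compare the lattices. For $1\leqslant r\leqslant n$, let $A^{k,r}$ and $B^{k,r}$ be the kernel and cokernel of $E:H^{k,r-1}\to H^{k,r}$. By \eqref{triangle} they are $\CO_K$-modules, and
$$
\det R\Gamma(\CX_{\CO_K},\Omega^{\geqslant r})=\bigotimes_k\big(\det B^{k,r}\otimes(\det A^{k,r})^{-1}\big)^{(-1)^k}.
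$$
By Lemma \ref{lemrat}, $A^{k,r}$ has finite length, and so do the kernel and cokernel of the natural map $\beta:B^{k,r}\to D^{k,r}$. The determinant of an $\CO_K$-module of length $l$ is $\pi^{-l}\CO_K\subset K$. Hence
$$
\det B^{k,r}\otimes(\det A^{k,r})^{-1}=\pi^{-m_{k,r}}\det D^{k,r},\qquad m_{k,r}:=-\ind\beta-\ell(A^{k,r}).
$$
Now consider the exact sequence of two-term complexes, with differential $E$,
$$
0\to[Z^{k,r-1}\to Z^{k,r}]\to[H^{k,r-1}\to H^{k,r}]\to[\FM^{k,r-1}\to\FM^{k,r}]\to[Q^{k,r-1}\to Q^{k,r}]\to0.
$$
The outer complexes have cohomology of finite length, since it vanishes when either $p$ or $E$ is inverted. Computing in two ways the Euler characteristic of the cone of the middle map, we get
$$
m_{k,r}=\ind(Z^{k,r-1}\to Z^{k,r})-\ind(Q^{k,r-1}\to Q^{k,r}).
$$

For $r=0$, the modules $Z^{k,r}$ and $Q^{k,r}$ are $\varphi^*Z^k$ and $\varphi^*Q^k$. For $r=n$, they are $Z^k$ and $Q^k$. Indeed $N^n\simeq E^nC$, so the free module $\varphi^*\FM^k$ contains a submodule of finite colength of $E^n\FM^k$; it therefore contains $E^n\FM^k$, and $\FM^{k,n}=E^n\FM^k$. The additivity of the index and the last assertion of Lemma \ref{lemnyg} now give
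$$
\sum_k(-1)^k\sum_{r=1}^nm_{k,r}=\varepsilon_v.
$$
Since $\lambda(\CX)=\bigotimes_{r=1}^n\det R\Gamma(\CX,\Omega^{\geqslant r})$, we have proved that
$$
\lambda(\CX)\otimes\CO_K=\pi^{-\varepsilon_v}\bigotimes_k\CL_{k,v}^{(-1)^k}.
$$
The metrics on $\ol\lambda(\CX)$ and $\bigotimes_k\ol\CL_k^{(-1)^k}$ are the same by definition, so the formula in (C) follows on taking degrees.

It remains to prove the vanishing criteria. If every $H^k(C)$ is free, then $Z^k=Q^k=0$ and $\varepsilon_v=0$. Under the second hypothesis of (C), freeness follows from Theorem \ref{thprism}(d). Under the first, $\varphi^*C\otimes^L\CO_K\simeq R\Gamma(\CX_{\CO_K},\Omega^\bullet)$ has free cohomology. So the rank in degree $k$ of a minimal free complex representing $C$ is the $k$-th Betti number of $X$. This is also the rank of $H^k(C)$. The differentials of the minimal complex therefore vanish, and the $H^k(C)$ are free. \qed

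\end{document}
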